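\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title[Scalar curvature and the area of homology classes]{Scalar Curvature and the Area of Homology Classes in Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Kronheimer--Mrowka--Stern inequality to all dimensions. On a closed hyperbolic $(n+1)$--manifold, $n\geq3$, the least hyperbolic area in a codimension one homology class $\alpha$ is at most
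$$(n(n-1))^{-n/2}\,\|R_g^-\|_{L^n}^{n/2}\,\|\alpha\|_{H,g}$$
for every Riemannian metric $g$, where $\|\alpha\|_{H,g}$ is the harmonic norm. The infimum over $g$ equals the area whenever $\alpha$ has a totally geodesic minimizer. The estimate comes from a sharp integral inequality for $S^1$--valued maps. Further consequences are Schoen's volume conjecture for hyperbolic manifolds and a rigidity theorem. We also prove a version for the Gromov norm on arbitrary closed manifolds, with a non-sharp constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X^{n+1},g)$ be a closed, connected, oriented Riemannian manifold. A class $\alpha\in H_n(X;\Z)$ is represented by the fibers of a map $u:X\to\R/\Z$, unique up to homotopy. Minimizing over these maps gives the \emph{harmonic norm} and the \emph{area norm},
$$\|\alpha\|_{H,g}:=\min\|du\|_{L^2},\qquad \M_g(\alpha):=\inf\|du\|_{L^1}.$$
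The second is the least area of a hypersurface representing $\alpha$. By duality \cite{Fed}, it is also the supremum of $\int_\alpha\omega$ over smooth closed $n$--forms with $|\omega|\leq1$. We use this description for top-dimensional classes as well, and we omit the subscript when the metric is hyperbolic. We write $R$ for scalar curvature and $R^-=\max\{-R,0\}$.

When $n=2$ and $X$ has no nonseparating spheres, the Thurston norm satisfies
\begin{equation}\label{KMS}
4\pi\|\alpha\|_{Th}\leq\|R_g^-\|_{L^2}\|\alpha\|_{H,g}.
\end{equation}
Kronheimer and Mrowka \cite{KM} proved this for irreducible $X$ using the Seiberg--Witten equations. Stern \cite{St} proved the general case by applying Gauss--Bonnet to the fibers of the harmonic map, and asked what can be learned about the fibers in higher dimensions. On a hyperbolic $3$--manifold we have $\M(\alpha)\leq2\pi\|\alpha\|_{Th}$, so \eqref{KMS} bounds hyperbolic area by the scalar curvature of an arbitrary metric. We show that this phenomenon persists in every dimension, with the corresponding sharp constant, although there is no Gauss--Bonnet theorem for the fibers.

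Our main result is the following inequality.

\begin{theorem}\label{main}
Let $n\geq3$, and let $M$ be a closed, oriented hyperbolic manifold of dimension $n$ or $n+1$. Let $F:X^{n+1}\to M$ and $u:X\to\R/L\Z$ be smooth maps, and let $\alpha$ be the class of the fibers of $u$. Then for every metric $g$ on $X$,
\begin{equation}\label{main.eq}
\int_X\big((n-1)|du|^2-R_g\big)_+^{\frac{n+1}2}\geq(n^2-1)^{\frac{n+1}2}\,L\,\M(F_*\alpha).
\end{equation}
\end{theorem}

Equality holds for the two projections of the product $M^n\times\R/L\Z$.

For the proof, we add a small multiple of $|dF|^2$ to the integrand and study sequences which almost minimize the resulting functional. Deforming them by graphs shows that, away from sets of small capacity, they split off a line and obey Bochner's inequality for the bound $\Ric\geq-(n-1)$. This is enough to run the barycenter method of Besson, Courtois and Gallot \cite{BCG} on most of the manifold. The exceptional sets could a priori carry all of the homology. We exclude this with a sharp degree inequality, proved in Section \ref{deg.sec}, in which positive scalar curvature suppresses the contribution of a region exponentially. The almost minimizers are studied in Section \ref{min.sec}, and the proof is completed in Section \ref{proof.sec}.

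The principal application is the higher-dimensional form of \eqref{KMS}.

\begin{theorem}\label{km}
Let $F:X^{n+1}\to M$ be as in Theorem \ref{main}. For every $\alpha\in H_n(X;\Z)$ and every metric $g$,
\begin{equation}\label{km.eq}
\M(F_*\alpha)\leq(n(n-1))^{-n/2}\,\|R_g^-\|_{L^n}^{n/2}\,\|\alpha\|_{H,g}.
\end{equation}
If $R_g\geq-n(n-1)$, then also $\M(F_*\alpha)\leq\M_g(\alpha)$. If \eqref{km.eq} is an equality between nonzero numbers, then the harmonic map dual to $\alpha$ has parallel gradient and Einstein fibers. In particular, $X$ is then isometrically covered by a cylinder.
\end{theorem}

Taking $F$ to be the identity, we get a statement about every codimension one class of every closed hyperbolic manifold of dimension at least four. As in \cite{KM,St}, stretching a neck turns the inequality into a characterization.

\begin{corollary}\label{char}
Let $M^{n+1}$ be closed, oriented and hyperbolic, $n\geq3$. If $\alpha\in H_n(M;\Z)$ has an area-minimizing representative which is embedded and totally geodesic, then
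$$\M(\alpha)=(n(n-1))^{-n/2}\inf_g\|R_g^-\|_{L^n}^{n/2}\|\alpha\|_{H,g}.$$
\end{corollary}

The special case in which $X$ is a Riemannian product and $\dim M=n$ is Schoen's volume conjecture \cite{Sch}.

\begin{corollary}\label{schoen}
Let $F:\Sigma^n\to M^n$ be a map of degree $d\neq0$ between closed, oriented manifolds, with $M$ hyperbolic and $n\geq3$. If $R_g\geq-n(n-1)$ on $\Sigma$, then $\Vol(\Sigma,g)\geq|d|\Vol(M)$. Equality holds only if $F$ is homotopic to a Riemannian covering.
\end{corollary}

For $n=3$, Corollary \ref{schoen} follows from Perelman's work, and Chen and Jin \cite{CJ} proved an area bound of the type in Theorem \ref{km} on $M^3\times S^1$. For $n\geq4$, the conjecture was known near the hyperbolic metric and under a Ricci bound \cite{BCG}; see \cite{McC} for a recent account. One cannot apply \cite{BCG} directly, because a scalar curvature bound does not control the volume entropy \cite{KSX}.

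The recent preprint \cite{OAI1} proves Gromov's inequality between scalar curvature and simplicial volume, with an unspecified constant. Combined with our graph deformation, it gives a version of \eqref{KMS} for the Gromov norm $\|\cdot\|_1$ of \cite{Gr82}, with no hypothesis on $X$.

\begin{theorem}\label{gromov}
For each $n\geq2$ there is a constant $C_n$ such that every class $\alpha\in H_n(X^{n+1};\Z)$ and every metric $g$ satisfy
$$\|\alpha\|_1\leq C_n\|R_g^-\|_{L^n}^{n/2}\|\alpha\|_{H,g}.$$
\end{theorem}

This is the only result here which depends on \cite{OAI1}. We do not determine the best $C_n$. Nor do we treat targets with $\dim M>n+1$, where calibrations need not be decomposable.

\begin{remark}
Several of our tools come from elsewhere. Section \ref{deg.sec} uses the Schoen--Yau descent \cite{SY1}, Gromov's $\mu$--bubbles \cite{Gr4}, and Perelman's weighted scalar curvature \cite{Per}. Our treatment of singular sets is modeled on the shielding arguments of \cite{LUY,BW,BZ,Bi}. The curvature formula for graphs is due to Schoen and Yau \cite{SY2}. Wang and Zhang \cite{WZ} used it to obtain Hessian bounds from small ADM mass, and weighted graph deformations also appear in \cite{OAI2}. We also use Struwe's monotonicity trick \cite{Str}, Nash's moment estimate \cite{Nash}, and an integral form of the sharp gradient estimate of Yau and Li--Wang \cite{LW}.
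\end{remark}

\section{A degree inequality}\label{deg.sec}

For a positive function $\rho$ on a Riemannian manifold, put
$$S_\rho:=R-4\rho^{-1/2}\Delta\rho^{1/2},\qquad\Delta_\rho:=\rho^{-1}\dv(\rho\nabla\,\cdot\,).$$
For compactly supported $\psi=\phi\sqrt\rho$ and any $G>0$, integration by parts gives
\begin{align}
\int4|d\psi|^2+R\psi^2&=\int(4|d\phi|^2+S_\rho\phi^2)\rho,\label{ground}\\
\int4|d\phi|^2\rho&\geq\int\big(|d\log G|^2-2G^{-1}\Delta_\rho G\big)\phi^2\rho.\label{hardy}
\end{align}
We write $R\succeq P$ if the left side of \eqref{ground} is at least $\int P\psi^2$ for all such $\psi$.

\begin{proposition}\label{deg}
Given $l\geq1$ and $\eps>0$, there is a continuous radial probability density $\Psi$ on $\R^l$, with $\Psi(z)\leq Ce^{-c|z|^2}$ for some $C,c>0$, which has the following property. Let $X^l$ be an oriented Riemannian manifold without boundary, with $R\succeq P$ for a continuous function $P$. Let $x:X\to\R^l$ be proper and locally Lipschitz, with $|dx|/(1+|x|)$ bounded. Then for all $\tau>0$,
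$$(1-\eps)|\deg x|\leq\tau^{-l/2}\int_X\Psi(x)\exp\Big(\frac{\tau|dx|^2-l}2-\tau P\Big).$$
\end{proposition}

\begin{proof}
By scaling, assume $\tau=1$. Fix $D>0$, and let $h:(-T,T)\to\R$ be an odd nondecreasing $C^1$ function which vanishes on $[-D,D]$ and is a positive multiple of $(T-t)^{-2}$ near $T$. Set $h=\pm\infty$ beyond $\pm T$. Define
$$\Theta(f):=2h'(f)|df|-h(f)^2,\qquad U(x):=\sum_j\big(|dx_j|^2+\Theta(x_j)\big),$$
with $\Theta(f)=-\infty$ where $|f|\geq T$. For smooth $f$, $\Theta(f)$ is continuous with values in $[-\infty,\infty)$. We will prove that smooth proper maps satisfy
\begin{equation}\label{slice}
\int e^{U(x)-P}\geq(2D\sqrt{2e})^l|\deg x|.
\end{equation}

This implies the proposition, as follows. Given a small $\kappa>0$, choose $h$ with $h'\leq\kappa$ and $h(t)\geq\kappa(t-D-1)$ until $h$ reaches a large value $h_1$, and with $h'=\kappa(h/h_1)^{3/2}$ afterwards. Then $T=O(h_1)$, so $|dx|=O(h_1)$ on $\{|x|_\infty\leq T\}$. For large $h_1$ we therefore have $2h'|dx_j|\leq2\kappa|dx_j|+h^2/2$, and hence
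$$U(x)\leq(1+\kappa)|dx|^2+l\kappa-\tfrac{\kappa^2}2\sum_j(|x_j|-D-1)_+^2.$$
Only a compact set contributes to \eqref{slice}, so the resulting inequality extends to Lipschitz maps by smoothing. Apply it to $x/\sqrt{2+2\kappa}$, take $D\gg1/\kappa$, and average over rotations of $\R^l$.

We prove \eqref{slice} by induction for a class of singular spaces. An \emph{$l$--slice} is a locally compact subset $\bar\Sigma=\Sigma\sqcup\mathcal S$ of a Euclidean space, where $\mathcal S$ is relatively closed and $\Sigma$ is a smooth oriented $l$--manifold. It carries a continuous function $P$ and a proper map $x:\bar\Sigma\to(-T',T')^l$, $T'>T$, which is locally the restriction of a smooth map. We require the following.
\begin{enumerate}
\item $\Sigma$ has locally finite volume in $\bar\Sigma$ and has no boundary as a current there. Thus $\deg x$ is defined by integrating forms.
\item $R\succeq P$ on $\Sigma$.
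\item Either $\mathcal S=\emptyset$, or else $l\geq7$, $\mathcal H^{l-6}(\mathcal S)=0$, and
$$\int(2|d\phi|^2+S_{\rho_0}\phi^2)\rho_0\geq\int P\phi^2\rho_0\qquad(\phi\in C_c^\infty(\Sigma))$$
for some weight $\rho_0$. Here $\log\rho_0$, its gradient, and the mean curvature vector of $\Sigma$ are locally bounded on $\bar\Sigma$.
\end{enumerate}
By Nash's embedding theorem, the preimage in $X$ of a large cube is a slice. For $l=0$, condition (2) says that $P\leq0$, and \eqref{slice} is clear.

Let $l\geq1$, fix $T<T_1<T_2<T_3<T'$, and work on the compact set $\{|x|_\infty\leq T_3\}$. Let $\mathcal N_r$ be the closed Euclidean $r$--neighborhood of the singular points in this set. If there are none, take $\mathcal N_r=\emptyset$, $\tilde x=x'$, $\zeta=0$ and $H=h(x_l)$ below.

\emph{Step 1: the remaining coordinates.} Write $x=(x',x_l)$. The set $x'(\mathcal S)$ is null, so we can choose $x_0\in(-D,D)^{l-1}$ and $r_0>0$ with $x_0\notin x'(\mathcal N_{r_0})$. Put
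$$\tilde x:=x'+\lambda(x_l)(x'-x_0).$$
Here $\lambda\geq0$ is smooth, vanishes for $x_l\leq T$, and is so large for $x_l\geq T_1$ that $|\tilde x|_\infty>T_2$ on $\mathcal N_{r_0}\cap\{x_l\geq T_1\}$. Note that $|\tilde x|_\infty<T_1$ implies $|x'|_\infty<T_1$.

\emph{Step 2: a gain near $\mathcal S$.} Fix $r<r_0$ and then a small $\delta>0$. Cover the singular points by finitely many balls $B(p_j,r_j/2)$ centered at singular points, with $\sum r_j^{l-6}\leq\delta$. Set
$$G(y):=1+\sum_jr_j^{l-6}|y-p_j|^{3-l},\qquad\zeta:=\log G.$$
By the bounds in (3),
$$\Delta_{\rho_0}|y-p|^{3-l}\leq-(l-3)|y-p|^{1-l}(1-C|y-p|)\leq C.$$
So \eqref{ground}, \eqref{hardy} and (3) give
\begin{equation}\label{gain}
R\succeq\hat P:=P+\tfrac12|d\zeta|^2-C\delta.
\end{equation}
Also $G\geq cr_j^{-3}$ on $B(p_j,2r_j)$, while $\zeta\to0$ locally uniformly off $\mathcal S$ as $\delta\to0$.

\emph{Step 3: the prescribed mean curvature.} Let $\Phi$ be a smooth nonincreasing function equal to $8/r$ on $(-\infty,1]$, to $0$ on $[2,2+4D]$, and to $-e^{t/2}$ for $t\geq3+4D$. Let $H_0=\Phi(\zeta)$ on $\mathcal N_{r/2}$, and $H_0=4/(r-\mathrm{dist}(\cdot,\mathcal S))_+$ elsewhere. Define $H$ to be the minimum of $h(x_l)$, of $H_0$, and, on each $B(p_j,2r_j)$, of $-4/(|y-p_j|-r_j)_+$. For small $\delta$, the last function is inactive near $\partial B(p_j,2r_j)$, since $H_0\leq-cr_j^{-3/2}$ there. Thus $H$ is continuous with values in $[-\infty,\infty]$.

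We have $2|\Phi'||d\zeta|\leq\frac14|d\zeta|^2+4\Phi'^2$, and $4\Phi'^2=\Phi^2$ for large $t$. Therefore $2|dH|-H^2\leq\Theta^*$ almost everywhere on $\{|H|<\infty\}$, where
$$\Theta^*:=\begin{cases}\Theta(x_l)&\text{off }\mathcal N_r,\\ \Theta(x_l)_++\frac14|d\zeta|^2+C_r1_{\{\zeta\geq1\}}&\text{on }\mathcal N_r.\end{cases}$$
This function is upper semicontinuous. The function
$$\xi:=\max\{-D,\min\{x_l,\,D,\,D+1-\zeta/2\}\}$$
equals $D$ where $H>0$ and $-D$ where $H<0$. It satisfies $|d\xi|^2\leq|dx_l|^2+\frac14|d\zeta|^2$.

\emph{Step 4: the weight.} The set $\mathcal K:=\{|x|_\infty\leq T_2\}\setminus\bigcup B(p_j,r_j/2)$ is compact in $\Sigma$. Choose smooth compact domains $\mathcal K\Subset\mathcal U'\Subset\mathcal U\subset\Sigma\cap\{|x|_\infty<T_3\}$. Choose smooth functions $V_1>U(\tilde x)$ and $V_2>\Theta^*$ on $\mathcal U$, and put $V=V_1+V_2$. Solve
$$-4\Delta\phi+(R-V)\phi+\phi\log\phi^2=0,\qquad\phi>0\text{ in the interior of }\mathcal U,\quad\phi|_{\partial\mathcal U}=0.$$
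A large constant is a supersolution, and a small multiple of the first Dirichlet eigenfunction on each component is a subsolution. Then $\rho=\phi^2$ has $S_\rho=V-\log\rho$, and testing \eqref{gain} with $\phi$ gives $\int(V-\hat P-\log\rho)\rho\geq0$. Put $I=\int\rho$. Jensen's inequality for the measure $\rho/I$, together with $e^{t^2}\geq\sqrt{2e}\,t$, yields
\begin{equation}\label{jensen}
\int_{\mathcal U}e^{V+|d\xi|^2-\hat P}\geq I\exp\Big(\frac1I\int|d\xi|^2\rho\Big)\geq\sqrt{2e}\int|d\xi|\rho.
\end{equation}

\emph{Step 5: the next slice.} Truncate $H$ at a large height $\pm\Lambda$ and smooth it slightly. This gives $\hat H$ with $2|d\hat H|-\hat H^2<V_2$. Let $\Omega$ minimize $\int_{\partial\Omega}\rho-\int_\Omega\hat H\rho$ among sets of finite perimeter in $\mathcal U'$, counting only interior perimeter. Comparison with the sets $\{\xi>t\}$, $|t|<D$, and the coarea formula give
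\begin{equation}\label{area}
\int_{\partial\Omega}\rho\leq\frac1{2D}\int|d\xi|\rho+o(1),
\end{equation}
where the error is due to the smoothing and is as small as we like.

Suppose $H=+\infty$ on a small ball $B_{s_0}\subset\mathcal U'$. Comparison with $\Omega\cup B_s$ and the isoperimetric inequality show that $v(s)=|B_s\setminus\Omega|$ satisfies $v^{1-1/l}+\Lambda v\leq Cv'$. Hence $B_{s_0/2}\subset\Omega$ for large $\Lambda$. The same argument applies to the complement where $H=-\infty$. Consequently, within $\mathcal K$, the set $\Omega$ contains a neighborhood of $\{x_l\geq T_1\}\setminus\mathcal N_{r_0}$. It avoids neighborhoods of $\{x_l\leq-T_1\}$ and of the spheres $\partial B(p_j,r_j/2)$.

It follows that $\tilde x$ maps $\bar\Sigma':=\partial\Omega\cap\mathcal K\cap\{|\tilde x|_\infty<T_1\}$ properly to $(-T_1,T_1)^{l-1}$. Let $\varpi$ be an $(l-1)$--form of integral one supported near $x_0$, and let $f$ increase from $0$ to $1$ within $(-D,D)$. The form $(1_\Omega-f(x_l))\,\tilde x^*\varpi$, restricted to $\mathcal K$, has compact support in its interior. Stokes' theorem gives $|\deg\tilde x|_{\Sigma'}|=|\deg x|$.

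By the regularity theory \cite{Mag}, the singular set of $\bar\Sigma'$ has dimension at most $l-8$. Its regular part $\Sigma'$ has bounded mean curvature. The second variation formula and the Gauss equation give
$$\int_{\Sigma'}(2|d\phi|^2+S^{\Sigma'}_\rho\phi^2)\rho\geq\int_{\Sigma'}P'\phi^2\rho,\qquad P':=S_\rho+\hat H^2-2|d\hat H|\geq V_1-\log\rho.$$
So $\Sigma'$ is an $(l-1)$--slice, and the inductive hypothesis gives
$$\int_{\Sigma'}\rho\geq(2D\sqrt{2e})^{l-1}|\deg x|.$$

Combine this with \eqref{jensen} and \eqref{area}, and let $V$ decrease to $U(\tilde x)+\Theta^*$. Off $\mathcal N_r$, the limiting integrand in \eqref{jensen} vanishes unless $|x_l|<T$, and there $\tilde x=x'$. On $\mathcal N_r$, the terms in $|d\zeta|^2$ cancel. We obtain
$$(2D\sqrt{2e})^l|\deg x|\leq e^{C\delta}\int e^{U(x)-P}+C\Vol(\mathcal N_r)+C'_r\Vol\{\zeta\geq1\}.$$
Letting $\delta\to0$ and then $r\to0$ proves \eqref{slice}.
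\end{proof}

Now return to the setting of Theorem \ref{main}. Fix a smooth closed $n$--form $\omega$ on $M$ with $|\omega|\leq1$, and put
$$\D:=\Big|\int_XF^*\omega\wedge du\Big|=L\,|\omega(F_*\alpha)|.$$
If $\dim M=n+1$, let $Y$ be the divergence-free vector field dual to $\omega$, so that $|Y|\leq1$, and let $N\geq1$ be a parameter. If $\dim M=n$, take $\omega$ to be the volume form, $Y=0$ and $N=1$. Put $l=\dim M+1$. Let $(\tilde F,\tilde u):\tilde X\to\Hy\times\R$ be the pullback of the universal cover of $M\times\R/L\Z$.

\begin{lemma}\label{avg}
Let $\xi(x,y,y')\in T_y\Hy\times\R$ be a locally Lipschitz, equivariant function of $(x,y,y')\in\tilde X\times\Hy\times\R$. Assume that its derivative is $O(1+|\xi|)$, and that it stays a bounded distance from $c(\log_y\tilde F(x),\,y'-\tilde u(x))$ for some $c>0$. Suppose that $R\succeq P$ on $\tilde X$ for a continuous function $P$ on $X$. Then $(1-\eps)\D\leq\int_X\mathcal I$, where
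$$\mathcal I(x):=\frac{\tau^{-l/2}}N\int_{\Hy\times\R}\Psi(\xi)\exp\Big(\frac{\tau(|d_x\xi|^2+N^2|\nabla_Y\xi|^2)-l}2-\tau P\Big)dy\,dy',$$
provided $\int_X\mathcal I$ stays finite when $|\nabla_Y\xi|$ is replaced by $|\nabla_y\xi|+|\xi|$.
\end{lemma}

\begin{proof}
If $\dim M=n$, apply Proposition \ref{deg} to each map $\xi(\cdot,y,y')$ and integrate over a fundamental domain in $(y,y')$.

If $\dim M=n+1$, choose independent uniform points $y_0,y_1\in M$. Form a loop $\gamma$ by following the flow of $Y$ from $y_0$ for time $\ell$, and returning through $y_1$ along two minimizing geodesics, each traversed in time $\mathrm{diam}\,M$. Give the family of loops the total mass $\Vol(M)/\ell$.

The flow preserves volume. So the flow segments have time density exactly $dy$, and the endpoints of each closing arc are independent and uniform. By symmetry, the closing arcs have average current zero. By the segment inequality \cite{CC}, their time density is at most $C(M)\ell^{-1}dy$. Hence the intersection numbers $\gamma\cdot F_*\alpha$ integrate to $\pm\omega(F_*\alpha)$.

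Give $\tilde X\times\R$ the metric $g+N^{-2}ds^2$, and take the quotient by the deck transformation of $\gamma$ combined with translation by its period. Choose a periodic orthonormal frame along $\gamma$ which rotates at rate $O(1/\ell)$. In this frame, $\xi(x,\tilde\gamma(s),y')$ is a proper map from the quotient to $\R^l$, of degree $\pm\gamma\cdot F_*\alpha$. Apply Proposition \ref{deg}, integrate over $\gamma$ and $y'\in[0,L]$, and unfold. By the finiteness hypothesis, the contributions of the closing arcs and of the rotation vanish as $\ell\to\infty$.
\end{proof}

From now on, put $m=n+1$ and $K=n-1$. For $a\geq0$, put
$$V_a:=a|dF|^2+K|du|^2.$$
Let $a>0$ and take $\xi=c(\log_y\tilde F,y'-\tilde u)$, with $c$ and $\tau$ small. The map $\log_y$ is $1$--Lipschitz, so $|d_x\xi|^2\leq V_a$, and $|\nabla_y\xi|\leq C(1+|\xi|)$. Lemma \ref{avg} then shows that
\begin{equation}\label{crude}
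R\geq V_a-mK\quad\Longrightarrow\quad\D\leq C(n,a)\Vol(X).
\end{equation}

\section{Almost minimizing metrics}\label{min.sec}

Let $V$ be a sum of energy densities of maps, such as $V_a$, and let $c_m=\frac{4(m-1)}{m-2}>4$. The quantity
$$\Y(g,V):=\sup_{\psi\geq0}\int_X-\frac1{2K}\big(c_m|d\psi|^2+(R-V)\psi^2\big)-\frac{m-2}2\psi^{\frac{2m}{m-2}}$$
is conformally invariant. Maximizing pointwise in $\psi$ shows that
\begin{equation}\label{Y.upper}
R\succeq P\quad\Longrightarrow\quad\Y(g,V)\leq\int\Big(\frac{V-P}{mK}\Big)_+^{m/2}.
\end{equation}
If $-c_m\Delta+R-V$ has a negative eigenvalue, sub- and supersolutions give a conformal metric with $R-V=-mK$. In that metric $\psi=1$ is the maximizer, and $\Y$ is the volume. Otherwise $\Y=0$, and there are conformal metrics of arbitrarily small volume with $R\geq V$.

Let $\mathcal V(a)$ be the infimum of $\Y(g,V_a)/\D$ over all $X,g,F,L,u$ with $\D\neq0$. We may assume that such data exist. The function $\mathcal V$ is finite and nondecreasing, and it is positive for $a>0$ by \eqref{crude}. Our goal is to prove
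\begin{equation}\label{goal}
\mathcal V(a)\geq1\quad\text{at each }a>0\text{ where }\mathcal V\text{ is differentiable.}
\end{equation}

Fix such an $a$, and let $a_i\downarrow a$. Choose data on manifolds $X_i$ with $\Y(g_i,V_{a_i})/\D_i\leq\mathcal V(a_i)+a_i-a$, normalized conformally so that $R=V_a-mK$. Testing with $\psi=1$ gives
$$\Y(g_i,V_{a_i})\geq\Vol(X_i)+\frac{a_i-a}{2K}\int|dF_i|^2.$$
Since $\Vol(X_i)\geq\mathcal V(a)\D_i$, we conclude that for some $0<\eps_i\to0$,
\begin{equation}\label{seq}
R=V_a-mK,\qquad\Vol(X_i)\leq(1+\eps_i)\mathcal V(a)\D_i,\qquad\fint|dF|^2\leq C.
\end{equation}

These properties pass, with the same constants, to connected finite covers of $X_i$. We may therefore replace $M$ by any fixed finite cover to which we lift the maps. We usually suppress the index $i$. All $L^2$ and $H^1$ norms below refer to the normalized volume measure. Fix a smooth nonincreasing $\beta_0$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $|\beta_0'|\leq2$. Put $\beta_1(t)=\beta_0(4-4t)$.

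For a second metric $g'$ with volume form $W\,dv_g$, let $S'$ be the weighted scalar curvature of $g'$ with weight $1/W$. Primes on norms refer to $g'$.

\begin{lemma}\label{test}
Let $u'$ be homotopic to $\kappa u:X\to\R/\kappa L\Z$. Let $V'$ be the potential $V_a$ formed from $g',F,u'$, and put $P=S'-V'+mK$. There is a smooth $\phi>0$ such that for every positive function $B$,
$$\fint4|d\phi|'^2+\Big(P-2K\log\frac WB\Big)\phi^2+2K(\phi-\sqrt B)^2\leq2K\Big(\fint B-\kappa+\kappa\eps_i\Big).$$
\end{lemma}

\begin{proof}
By \eqref{seq}, $\Y(g',V')\geq\kappa(1-\eps_i)\Vol(X,g)$. Write the maximizer as $\psi=\phi/\sqrt W$. Using $c_m>4$, \eqref{ground}, and $\frac{m-2}2\psi^{4/(m-2)}\geq\frac{m-2}2+\log\psi^2$, we get
$$\Y(g',V')\leq\int\Big(-\frac{4|d\phi|'^2+P\phi^2}{2K}+\phi^2\Big(1-\log\frac{\phi^2}W\Big)\Big)dv_g.$$
Finally, $\phi^2(1-\log(\phi^2/B))\leq B-(\phi-\sqrt B)^2$.
\end{proof}

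Our main supply of competitors is the following.

\begin{lemma}\label{graph}
Let $v$ be a smooth map from a closed manifold to $\R$ or to a circle, and let $t,\mu>0$. There is a smooth function $z$ such that $w=v+z$ solves
$$\dv(\nabla w/W)=\mu z,\qquad W:=\sqrt{1+t^2|dw|^2}.$$
It minimizes $\int t^{-2}(W-1)+\frac\mu2z^2$. If $v$ is real valued, then $\min v\leq w\leq\max v$. The metric $g'=g+t^2dw^2$ satisfies
\begin{equation}\label{SY}
S'\geq R+|\mathrm{II}|^2+2\mu t^2\,\frac{|dw|^2-\langle dv,dw\rangle}W,
\end{equation}
where $\mathrm{II}=t\nabla^2w/W$ is the second fundamental form of the graph of $tw$, measured with $g'$.
\end{lemma}

\begin{proof}
The graph has mean curvature $H=t\mu z$. Let $\nu$ be its normal. The Jacobi equation for vertical translation and the Gauss equation read
\begin{align*}
\Delta'\log W&=|\mathrm{II}|^2+\Ric(\nu,\nu)+t\langle dH,dw\rangle/W+|d\log W|'^2,\\
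R'&=R-2\Ric(\nu,\nu)+H^2-|\mathrm{II}|^2.
\end{align*}
Since $S'=R'+2\Delta'\log W-|d\log W|'^2$, this gives \eqref{SY}. The maximum principle bounds $z$, and gives the stated range of $w$. At a maximum of $W$, the first identity bounds $|dw|$. Existence follows by the continuity method, replacing $dv$ by $s\,dv$ for $s\in[0,1]$. Minimality follows from convexity.
\end{proof}

We first show that $X_i$ asymptotically splits off a line.

\begin{lemma}\label{split}
There are smooth maps $\bar u=u+z$ and cutoffs $\vartheta:X\to[0,1]$, with $\|1-\vartheta\|_{H^1}\to0$, such that $\frac12\leq|d\bar u|\leq2$ on $\{\vartheta>0\}$ and
$$\nabla^2\bar u,\quad dF(\nabla\bar u),\quad|d\bar u|-1,\quad z\ \longrightarrow0\quad\text{in }L^2(\{\vartheta>0\}).$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{graph} with $v=u$, $t=\eps_i^{1/4}$ and $\mu=\frac K2(1+2t^2)$. Put $s=|dw|$ and $p=\langle du,dw\rangle/W$. Take $du'=du+\frac{t^2}2dw$, so that $\kappa=1+t^2/2$. Then
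$$|du'|'^2=|du|^2-t^2p^2+\frac{t^2p}W+\frac{t^4s^2}{4W^2},\qquad|dF|'^2=|dF|^2-\frac{t^2|dF(\nabla w)|^2}{W^2}.$$
Also $t^2s^2/W=W-1/W\geq2\log W$. With $p_0:=\frac12(1+2t^2+W^{-1})\leq1+t^2$, \eqref{SY} gives
\begin{gather*}
P-2K\log W\geq\Gamma-Kt^2(1+t^2)^2,\\
\Gamma:=|\mathrm{II}|^2+\frac{Kt^4s^2}W+\frac{at^2|dF(\nabla w)|^2}{W^2}+Kt^2(p-p_0)^2.
\end{gather*}
Lemma \ref{test} with $B=1$ now yields
$$\fint4|d\phi|'^2+\Gamma\phi^2+2K(\phi-1)^2\leq Kt^2(1+t^2)^2\fint(\phi^2-1)+Ct^4.$$
By Young's inequality, the left side is $O(t^4)$.

Hence $\Omega:=\{\phi>\frac12,\ ts<1\}$ has measure tending to $1$, and $s$ is bounded in $L^2(\Omega)$. The quantities $d\phi$, $\nabla^2w$, $dF(\nabla w)$ and $p-p_0$ tend to zero in $L^2(\Omega)$. So does $z$, because $|z|\leq C|\nabla^2w|$ on $\Omega$ by the equation.

Let $\zeta=\beta_1(\phi)f(s)$, where $f$ is any Lipschitz function of compact support. Then
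$$\fint\zeta(s^2-1)=\fint\zeta\langle dw,dz\rangle+o(1)=-\fint z\dv(\zeta\nabla w)+o(1)\to0.$$
Taking $f$ to be $s^2-1$ times a cutoff shows that $s\to1$ in measure. Set $\bar u=w$ and $\vartheta=\beta_1(\phi)f(s)$, where now $f$ is a cutoff supported in $(\frac12,2)$ and equal to $1$ near $1$.
\end{proof}

Next we prove a weak Ricci bound. Put
$$E(Z):=\Ric(Z,Z)+K|Z|^2-a|dF(Z)|^2.$$
We will use the identity
\begin{equation}\label{ricci}
\Ric(Z,Z')=\dv Z\dv Z'-\tr(\nabla Z\circ\nabla Z')+\dv(\nabla_{Z'}Z-Z'\dv Z).
\end{equation}

\begin{lemma}\label{weak}
Suppose the smooth vector fields $Z_i$ are bounded in $L^\infty$ and in $H^1$. Then there are smooth cutoffs $\chi_i$ with $\|1-\chi_i\|_{H^1}\to0$ and $\liminf\fint\chi^2E(Z)\geq0$.
\end{lemma}

\begin{proof}
Let $k=|\nabla Z|^2+|dF|^2$ and $G=(1-\Delta)^{-1}k\geq0$, so that $\fint G\leq C$. Fix $\Lambda\geq1$ and let $\chi=\beta_0(G/\Lambda)$. Testing the equation with $\min\{G,2\Lambda\}$ gives $\|1-\chi\|_{H^1}^2\leq C/\Lambda$.

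Put $\hat Z=\chi Z$ and $b^2=|\nabla\hat Z|^2+|dF(\hat Z)|^2$. Applying \eqref{hardy} to $G+\Lambda$ gives
\begin{equation}\label{form}
\fint b^2\phi^2\leq C_\Lambda\|\phi\|_{H^1}^2\quad\text{for all }\phi.
\end{equation}
For small $t>0$, define $g'^{-1}=g^{-1}-t\hat Z\otimes\hat Z$, and keep $u'=u$. The difference of the two connections is $O(t|\nabla\hat Z|)$, and $d\log W$ is its trace. The transformation law for the Ricci tensor therefore gives
$$S'=R-t\Ric(\hat Z,\hat Z)+\dv J+O(t^2b^2),\qquad|J|\leq Ctb.$$
By \eqref{ricci}, after changing $J$ we have $P\geq tP_0+\dv J-Ct^2b^2$, where
$$P_0:=\tr(\nabla\hat Z\circ\nabla\hat Z)-(\dv\hat Z)^2+a|dF(\hat Z)|^2=O(b^2).$$
Apply Lemma \ref{test} with $B=W=1+\frac t2|\hat Z|^2+O(t^2)$, and put $e=\|\phi-1\|_{H^1}$. By \eqref{form}, for $t$ small depending on $\Lambda$,
$$ce^2+t\fint P_0-C_\Lambda(te+t^2)\leq Kt\fint|\hat Z|^2+2K\eps_i.$$
Since $\fint E(\hat Z)=\fint K|\hat Z|^2-P_0$, we get $\fint E(\hat Z)\geq-C_\Lambda t-2K\eps_i/t$. Let $i\to\infty$ and then $t\to0$. Finally, let $\Lambda=\Lambda_i\to\infty$ sufficiently slowly.
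\end{proof}

Write $\mathcal R_\mu=\mu(\mu-\Delta)^{-1}$. The next proposition is all that we need from the Ricci bound.

\begin{proposition}\label{grad}
Let $\varphi$ be a smooth $\ell$--Lipschitz function on $M$, with $\ell>0$.
\begin{enumerate}
\item[(a)] If $f=\mathcal R_n(\varphi\circ F)$, then $(|df|-n\ell/\sqrt a)_+\to0$ in $L^2$.
\item[(b)] For each $\eps>0$ there is $\delta=\delta(n,a,\ell,\eps)>0$ with the following property. If $\eps\leq\varphi\leq2$ and $f=\mathcal R_\delta(\varphi\circ F)$, then $(|df|-(n-1+\eps)f)_+\to0$ in $L^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\mu>0$, and put $v=\varphi\circ F$ and $f=\mathcal R_\mu v$. Let $w$ be given by Lemma \ref{graph} with $t=\sqrt{\eps_i}$. Write $s=|dw|$ and $k=\mu(w-v)$.

\emph{Step 1: a Hessian bound.} By minimality, $\fint(W-1)\leq Ct^2$. Since $\langle dv,dw\rangle\leq\ell|dF(\nabla w)|$, \eqref{SY} with $u'=u$ gives
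$$P\geq|\mathrm{II}|^2-2\mu t^2\ell\frac{|dF(\nabla w)|}W+at^2\frac{|dF(\nabla w)|^2}{W^2}\geq|\mathrm{II}|^2-\frac{\mu^2\ell^2t^2}a.$$
Lemma \ref{test} with $B=W$ then gives $\fint|d\phi|'^2+|\mathrm{II}|^2\phi^2+(\phi-1)^2\leq Ct^2$. So $\Omega:=\{\phi>\frac12,\ ts<1\}$ has measure tending to $1$. The quantities $\nabla^2w$, $s$ and $t^{-1}d\phi$ are bounded in $L^2(\Omega)$.

For $b>2$, let $\theta_b=\beta_1(\phi)\beta_1(\vartheta)\beta_0(\log s/\log b)$. Then
$$\limsup_i\fint(1-\theta_b)+(1+s^2)|d\theta_b|^2\leq C/\log b.$$
Let $\beta(w,s)\geq0$ vanish near $s=0$ and have a smooth square root. Assume that $\beta$, $s\partial_s\beta$ and $s\partial_w\beta$ are bounded. Apply Lemma \ref{weak} to $\theta_b\sqrt\beta\,\nabla w$, and let $b=b_i\to\infty$ sufficiently slowly. We obtain cutoffs $\theta$, supported in $\Omega\cap\{\vartheta\geq\frac12,\ s\leq b^2\}$, with
\begin{equation}\label{cut}
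\fint(1-\theta)+(1+s^2)|d\theta|^2\to0,\qquad\liminf\fint\theta^2\beta E(\nabla w)\geq0.
\end{equation}
We may also require $tb^2\to0$ and $b^2\|\nabla\mathsf T\|_{L^2}\to0$, where $\mathsf T:=\vartheta\nabla\bar u$. By the equation, $\Delta w-k\to0$ in $L^2(\operatorname{supp}\theta)$.

\emph{Step 2: comparison with $f$.} The functions $f$ and $w$ are uniformly bounded, and $\|df\|_{L^2}\leq C$. Subtract their equations and test with $\theta^2(f-w)$. By \eqref{cut}, and since $W\to1$ uniformly on $\operatorname{supp}\theta$, we get $\theta(f-w)\to0$ and $\theta(df-dw)\to0$ in $L^2$. Testing the equation for $f$ with $(1-\theta)^2f$ gives $(1-\theta)df\to0$ in $L^2$. It therefore suffices to prove (a) and (b) for $w$, with the weight $\theta$.

\emph{Step 3: Bochner's inequality.} Integrate the Bochner formula for $w$ against $\zeta=\theta^2\beta$. The field $\zeta\nabla w$ has divergence bounded in $L^2$. So we may replace $\Delta w$ by $k$ in the term $\fint\Delta w\dv(\zeta\nabla w)$, and then integrate by parts again. We have
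$$\langle dk,dw\rangle+a|dF(\nabla w)|^2\geq\mu s^2-\mu^2\ell^2/4a.$$
Hence \eqref{cut} gives
\begin{equation}\label{boch}
\fint\theta^2\Big[\beta\Big(|\nabla^2w|^2+(\mu-K)s^2-\frac{\mu^2\ell^2}{4a}\Big)+s\langle ds,d\beta\rangle\Big]\leq o(1).
\end{equation}
For (a), take $\mu=K+1$. Let $\beta(s)$ be nondecreasing, equal to $0$ for $s\leq\frac34n\ell/\sqrt a$ and to $1$ for $s\geq n\ell/\sqrt a$. Then \eqref{boch} gives $\fint\theta^2\beta s^2\to0$, which proves (a).

\emph{Step 4: the flat direction.} Put $Z=\theta\nabla w$ and $e=\langle\mathsf T,Z\rangle$. In $L^2$ we have
$$\dv Z=\theta k+o(1),\qquad\nabla e=\nabla_{\mathsf T}Z+o(1)=\theta\nabla^2w(\mathsf T,\cdot)+o(1).$$
Apply \eqref{ricci} to the pairs $(\mathsf T,eZ)$ and $(e\mathsf T,Z)$, which have the same Ricci pairing. For the first pair, the integral tends to zero because $b^2\nabla\mathsf T\to0$. For the second, it is $\fint\theta k\,\mathsf T(e)-|\nabla e|^2+o(1)$. Since $\mathsf T(v)\to0$ in $L^2$ by Lemma \ref{split},
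$$\fint|\nabla e|^2=-\fint e\,\theta\,\mathsf T(k)+o(1)=-\mu\fint e^2+o(1).$$
Hence $\theta\nabla^2w(\mathsf T,\cdot)\to0$ in $L^2$. On $\operatorname{supp}\theta$ we have $|\mathsf T|\geq\frac14$. The refined Kato inequality on the $n$--dimensional space $\mathsf T^\perp$ then gives, for each $c<1/K$,
\begin{equation}\label{kato}
|\nabla^2w|^2\geq(1+c)|ds|^2-C_c\big((\Delta w)^2+|\nabla^2w(\mathsf T,\cdot)|^2\big).
\end{equation}

\emph{Step 5: the sharp estimate.} Put $L_0=K+\eps/2$ and fix $c\in(K/L_0^2,1/K)$. Take $\beta=\chi(s/w)\,s^{-1-c}w^{1-c}$, where $\chi$ increases from $0$ at $L_0$ to $1$ at $K+\eps$. Insert \eqref{kato} in \eqref{boch}. The terms $\beta|ds|^2$ cancel, and we are left with
$$\fint\theta^2\Big[-\beta(Ks^2+C\mu^2)+(1-c)\beta\frac sw\langle ds,dw\rangle+s^{-c}w^{1-c}\langle ds,d\chi\rangle\Big]\leq o(1).$$
Here $C=C(n,a,\ell,\eps)$. On the other hand, testing $\Delta w=k+o(1)$ with $\theta^2\beta s^2/w$ gives
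$$\fint\theta^2\Big[\beta\frac{ks^2}w-c\beta\frac{s^4}{w^2}+(1-c)\beta\frac sw\langle ds,dw\rangle+s^{1-c}w^{-c}\langle dw,d\chi\rangle\Big]=o(1).$$
Subtracting, we find
$$\fint\theta^2\Big[\beta\Big(c\frac{s^4}{w^2}-Ks^2-\frac{ks^2}w-C\mu^2\Big)+s^{-c}w^{2-c}\chi'\,|d(s/w)|^2\Big]\leq o(1).$$
On the support of $\beta$ we have $s\geq L_0w\geq\eps$ and $|k|\leq2\mu$. Since $cL_0^2>K$, the inner bracket is at least a positive multiple of $s^4$ once $\mu=\delta(n,a,\ell,\eps)$ is small. Thus $\fint\theta^2\chi s^{3-c}\to0$, which proves (b).
\end{proof}

\section{Derivation of the inequality}\label{proof.sec}

We now prove \eqref{goal}. Fix a small $\eps>0$ and put $\eta=\eps^3$. We will choose, in this order, constants $\eps_1$, $\delta$, $N$, $\tau$ and $\Lambda$. We then replace $M$ by a finite cover of injectivity radius at least $5\Lambda$, which exists by residual finiteness. The limit $i\to\infty$ is taken last.

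Constants $C$ depend only on $n$, $a$ and the bound in \eqref{seq}. Constants $C_\eps$ may also depend on $\omega,\eps,\eps_1,\delta,N$. Constants $C_*$ may depend on everything except $i$.

\subsection*{Two families of measures}
Let $\{z_j\}$ be a maximal $1$--separated set in $M$. Let $\phi_j$ be a smooth partition of unity with $\phi_j$ supported in $B(z_j,2)$ and $\sum|d\phi_j|\leq C$. Define
$$p_j:=\mathcal R_n(\phi_j\circ F),\qquad q_j:=\mathcal R_\delta(\phi_j\circ F).$$
We regard $p$ and $q$ as probability measures on the net, depending on a point of $X$. Write $p(\varphi)=\sum\varphi(z_j)p_j$, and let $\mathfrak d(p)=\sum p_jd_j$, where $d_j=d(F,z_j)$.

These measures stay near $F$ on average. Indeed, let $J=\fint\sum|dq_j|^2/q_j$, omitting the indices with $q_j\equiv0$. Since $\sum e^{-Cd_j}\leq C$,
$$J=\delta\fint\sum(\phi_j\circ F-q_j)\log q_j\leq-\delta\fint\sum q_j\log q_j\leq C\delta\fint(1+\mathfrak d(q)).$$
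On the other hand,
$$\delta\fint(\mathfrak d(q)-2)\leq\fint\sum d_j\Delta q_j\leq\fint|dF|\sum|dq_j|\leq C\sqrt J.$$
The same argument applies to $p$. So, independently of the cover,
\begin{equation}\label{moment}
\fint\mathfrak d(p)+\mathfrak d(q)\leq C_\eps.
\end{equation}

The function $\sum\varphi(z_j)\phi_j$ has Lipschitz constant at most $C\,\mathrm{Lip}(\varphi)$. Apply Proposition \ref{grad} to finitely many such functions, adding a small constant in case (b). If $\delta$ is small in terms of $\eps_1$, the following estimates hold on a set of measure tending to $1$:
\begin{align}
|dp(\varphi)|&\leq C&&\text{for all $1$--Lipschitz }\varphi,\label{G1}\\
|dq(\varphi)|&\leq(n-1)q(\varphi)+\eps_1&&\text{for all $\eps_1^{-1}$--Lipschitz }\varphi:M\to[0,1].\label{G2}
\end{align}
Finitely many functions suffice because the net is finite and the constants have room to spare. The proposition also gives $(|dp|+|dq|-C_*)_+\to0$ in $L^2$.

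\subsection*{The exceptional set}
Choose smooth functions $k>(|dp|+|dq|-C_*)_+^2+|d\vartheta|^2$ with $\fint k=t^4\to0$. Let $G=(1-\Delta)^{-1}k$, and put
$$\chi:=\beta_1(\vartheta)\,\beta_0\Big(\frac{\log(G/t^3)}{\log(1/t)}\Big).$$
Then $\chi=1$ on a set of measure tending to $1$, and $G\leq t$ where $\chi>0$. Therefore
\begin{equation}\label{absorb}
(|dp|+|dq|+|d\chi|)^2\,1_{\{\chi>0\}}\leq C_*+o(1)\big(|d\log G|^2+k/G\big),
\end{equation}
with the $o(1)$ uniform on $X$. By \eqref{hardy}, $R\succeq P$ on $\tilde X$, where
\begin{equation}\label{P}
P:=V_a-mK-2+|d\log G|^2+2k/G.
\end{equation}
Let $\mathcal G$ be the set where \eqref{G1} and \eqref{G2} hold, $\chi=1$, $|\bar u-u|\leq1$, and $|d\bar u|\leq1+\eps$. Its measure tends to $1$. Let
$$\mathcal G':=\mathcal G\cap\{\mathfrak d(p)+\mathfrak d(q)\leq\sqrt\Lambda\}.$$

\subsection*{The barycenter}
Define functions $\rho_0,\rho_1$ by
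$$\rho_0'(r)=r\,\beta_0(r/\Lambda),\qquad\rho_1'(r)=\tanh r\;\beta_0(r/\Lambda).$$
We view them as functions of $y\in M$ through $r=d(y,z)$, and put $v_z=\nabla\rho_1$. For $r\leq\Lambda$ we have $\nabla^2\rho_0\geq I$ and $\nabla^2\rho_1=I-v_z\otimes v_z$. For all $r$ we have $\nabla^2\rho_0\geq-4I$ and $\nabla^2\rho_1\geq-2\Lambda^{-1}I$. The first three derivatives of $\rho_1$ are bounded. For fixed $y$, the quantities $\nabla\rho_0$, $\nabla\rho_1$ and $\nabla^2\rho_1$ are Lipschitz in $z$. All these bounds are uniform in $\Lambda$.

Consider a point of $X$ where $\mathfrak d(p)\leq\Lambda/100$. For $y\in B(F,\Lambda/30)$, the $p$--mass outside $B(y,\Lambda)$ is at most $1/20$. So $\sum p_j\rho_0(d(\cdot,z_j))$ has Hessian at least $\frac34I$ on this ball. It has a unique critical point $b_0$ there, with $d(F,b_0)\leq\frac43\mathfrak d(p)$. Next, the function
$$\mathcal B:=\sum q_j\rho_1(d(\cdot,z_j))+\tfrac\eta2d(\cdot,b_0)^2$$
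has Hessian at least $\frac\eta2I$ on $B(b_0,\Lambda)$, if $\Lambda$ is large. It has a unique critical point $b$ there, with $d(b_0,b)\leq2/\eta$. Locally, $b$ is a smooth function of $(p,q)$ alone, and $d(F,b)\leq\Lambda/50$.

At $b$, put $Q=\nabla^2\mathcal B$ and $v_j=v_{z_j}$, and set
$$H=\sum q_jv_j\otimes v_j,\qquad H_\eps=H+\eps^4I,\qquad\mathsf E=\frac{n-1}{\sqrt n}\,Q^{-1}H_\eps^{1/2}.$$
We have $|\mathsf E|+|\mathsf E^{-1}|\leq C_\eps$.

\begin{lemma}\label{bary}
Suppose that $\eps_1$ is small and $\Lambda$ is large. At points of $\mathcal G$ where $b$ is defined,
$$|\mathsf E^{-1}db|\leq\sqrt n\,(1+C\eps),\qquad|\nabla\mathsf E|\leq C_\eps.$$
On $\mathcal G'$, the operator norm of $\wedge^n\mathsf E$ is at most $1+C\eps$.
\end{lemma}

\begin{proof}
By \eqref{G1}, $|db_0|\leq C$. Differentiating $\nabla\mathcal B(b)=0$ gives
$$Q\,db=-\sum v_j\otimes dq_j+O(\eta).$$
Triangulate a neighborhood of the unit ball of $T_bM$ with mesh $\eps^4$. Let $e_\nu$ be the vertices and $\psi_\nu$ the barycentric coordinates, and put $q^\nu=\sum_j\psi_\nu(v_j)q_j$. Then $\sum v_j\otimes dq_j=\sum e_\nu\otimes dq^\nu$. For small $\eps_1$ and any linear map $\mathsf L$, \eqref{G2} gives
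\begin{align*}
\Big\langle\mathsf L,\sum v_j\otimes dq_j\Big\rangle&\leq\sum|\mathsf L^Te_\nu|\big((n-1)q^\nu+\eps_1\big)\\
&\leq(n-1)\sum q_j|\mathsf L^Tv_j|+C\eps^4|\mathsf L|\ \leq\ (n-1+C\eps^2)|H_\eps^{1/2}\mathsf L|.
\end{align*}
Since $\eta|H_\eps^{-1/2}|\leq C\eps$, this proves the first estimate. The second follows from it, from \eqref{G1} and \eqref{G2}, and from the uniform bounds on $\rho_1$.

On $\mathcal G'$, the $q$--mass outside $B(b,\Lambda)$ is $O(\Lambda^{-1/2})$. Hence $Q\geq(1+\eta/2)I-H$. Let $\Pi$ be the image under $\mathsf E$ of some $n$--plane. Let $h_1,\dots,h_n$ be the eigenvalues of the quadratic form $H$ restricted to $\Pi$, so that $\sum h_i\leq1$. Project the identity $Q\mathsf E=\frac{n-1}{\sqrt n}H_\eps^{1/2}$ to $\Pi$ and take determinants. The Jacobian of $\mathsf E$ on the given plane is then at most
$$\Big(\frac{n-1}{\sqrt n}\Big)^n\prod_i\frac{(h_i+\eps^4)^{1/2}}{1-h_i+\eta/2}.$$
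This expression increases with each $h_i$, so we may assume $\sum h_i=1$. The numbers $h_i'=(h_i+\eps^4)/(1+n\eps^4)$ have sum one and satisfy $1-h_i'\leq1-h_i+\eta/2$. We finish with the inequality of \cite[Appendix B]{BCG}: for $n\geq3$, positive numbers $h_i'$ with sum one satisfy
$$\prod_i\frac{\sqrt{h_i'}}{1-h_i'}\leq\Big(\frac{\sqrt n}{n-1}\Big)^n.\qedhere$$
\end{proof}

Define $A:=(\mathsf E\mathsf E^T+N^2Y\otimes Y)^{-1/2}$ on $T_bM$. Both $A\mathsf E$ and $NAY$ have operator norm at most one. If $\dim M=n+1$, then
$$\det A^{-2}=(\det\mathsf E)^2+N^2|\mathrm{adj}(\mathsf E)Y|^2.$$
So, choosing $N$ large in this case, we have in both cases
\begin{equation}\label{A}
|A\,db|^2+N^2|AY|^2+|d\bar u|^2\leq l+C\eps,\qquad\frac1{N\det A}\leq1+C\eps\qquad\text{on }\mathcal G'.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\sigma=\chi\,\beta_0(200\,\mathfrak d(p)/\Lambda)$ and $\theta=(2\sigma-1)_+$. Let $b'$ be the point at the fraction $\min\{1,2\sigma\}$ of the short geodesic from $F$ to $b$. Thus $b'=F$ where $\sigma=0$, and $b'=b$ where $\theta>0$. Lift these maps to $\tilde X$ along that geodesic, and lift $\bar u=u+z$ as $\tilde u+z$. We keep the same letters for the lifts.

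Let $\pi$ denote nearest point projection to the unit ball. Move $A$ from $b$ to $y$ by parallel transport along the geodesic; in $\Hy$, this transport has uniformly bounded derivatives in both endpoints. With $c=\eps\min\{1,\sqrt a\}$, define
$$\xi:=c\big(\log_yb',\ y'-\tilde u\big)+\tau^{-1/2}\theta\,\big(A\,\pi(\log_yb),\ \pi(y'-\bar u)\big).$$
The first component has length at least $c\,d(y,b')$. The second increases in $y'$ with slope at least $c$. Hence, for $\tau$ small,
\begin{equation}\label{mass}
\int\Psi(\xi)e^{C_\eps\tau|\xi|^2}dy\,dy'\leq C_\eps\quad\text{at every point of }X.
\end{equation}

We estimate the function $\mathcal I$ of Lemma \ref{avg}, with $P$ given by \eqref{P}. Apart from its effect through $p$ and $q$, the map $F$ enters $\xi$ through $b'$ and $\sigma$. By convexity of the distance, and since $d(F,b)\leq\Lambda/50$, its contribution to $|d_x\xi|$ is at most $(Cc+C_\eps\tau^{-1/2}\Lambda^{-1})|dF|$. So for large $\Lambda$,
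\begin{multline}\label{dxi}
|d_x\xi|+N(|\nabla_y\xi|+|\xi|)\leq\tfrac12\sqrt{V_a}+C_\eps(\tau^{-1/2}+|\xi|)\\
+C_*(|dp|+|dq|+|d\chi|)1_{\{\chi>0\}}.
\end{multline}
By \eqref{G1} and Lemma \ref{bary}, the last term can be omitted almost everywhere on $\mathcal G$.

The term $V_a$ in $P$ absorbs the first term of \eqref{dxi}. For large $i$, \eqref{absorb} shows that the rest of $P$ absorbs the last term, up to a constant $C_*$. By \eqref{mass}, the finiteness hypothesis of Lemma \ref{avg} holds, and
\begin{equation}\label{I1}
\mathcal I\leq C_*\ \text{ on }X,\qquad\mathcal I\leq C_\eps\tau^{-l/2}\ \text{ on }\mathcal G.
\end{equation}

On $\mathcal G'$ we have $\theta=1$ and $b'=b$, so
\begin{equation}\label{large}
\sqrt\tau\,|\xi|\geq C_\eps^{-1}\min\{1,\ d(y,b)+|y'-\bar u|\}-\sqrt\tau.
\end{equation}
Up to errors of order $d(y,b)$, the derivatives of $\log_yb$ in $x$ and along $Y$ are $db$ and $-Y$. Thus \eqref{A} and \eqref{large} give
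$$\sqrt\tau\,\big(|d_x\xi|^2+N^2|\nabla_Y\xi|^2\big)^{1/2}\leq\sqrt{l+C\eps}+C_\eps\sqrt\tau\,(1+|\xi|)+\eps\sqrt\tau\,|du|.$$
The exponent in $\mathcal I$ is therefore at most $C\eps+C_\eps\tau(1+|\xi|^2)$.

Now rescale $(y,y')$ by $\sqrt\tau$ about $(b,\bar u)$. In the new variables, $\xi$ converges as $\tau\to0$ to a translate of a linear map of determinant $\pm\det A$. The convergence is uniform over $\mathcal G'$, $\Lambda$ and $i$. The tails are uniformly negligible by \eqref{large}, \eqref{mass} and the Gaussian decay of $\Psi$. Since $\int\Psi=1$, \eqref{A} shows that for small $\tau$,
\begin{equation}\label{I2}
\mathcal I\leq1+C\eps\quad\text{on }\mathcal G'.
\end{equation}

By \eqref{moment}, the set $\mathcal G\setminus\mathcal G'$ has measure at most $C_\eps\Lambda^{-1/2}$. Combining Lemma \ref{avg}, \eqref{I1} and \eqref{I2}, we obtain
$$(1-\eps)\frac{\D_i}{\Vol(X_i)}\leq1+C\eps+C_\eps\tau^{-l/2}\Lambda^{-1/2}+C_*\,o(1).$$
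Choose $\Lambda$ so that the third term is less than $\eps$, and let $i\to\infty$. By \eqref{seq}, $(1-\eps)/\mathcal V(a)\leq1+C\eps$. Since $\eps$ is arbitrary, \eqref{goal} follows.

Finally, apply \eqref{goal} and \eqref{Y.upper} to the given data. Let $a\to0$ through points of differentiability, and take the supremum over $\omega$. We conclude that
\begin{equation}\label{spec}
R\succeq P\quad\Longrightarrow\quad L\,\M(F_*\alpha)\leq\int\Big(\frac{K|du|^2-P}{mK}\Big)_+^{m/2}.
\end{equation}
The case $P=R$ is \eqref{main.eq}.
\end{proof}

\section{Scalar curvature and the harmonic norm}\label{app.sec}

In this section, $u:X\to\R/\Z$ is any smooth map whose fibers represent $\alpha$. Two reductions will be used twice.

First, suppose that $R_g\geq-n(n-1)$. For a positive integer $j$, apply Lemma \ref{graph} to $v=ju:X\to\R/j\Z$, with $t=1$ and $\mu$ small. For any $\eps>0$, we obtain a metric $g'$ and a map $w$ homotopic to $v$, with
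\begin{equation}\label{stretch}
|dw|'\leq1,\qquad R'\succeq-n(n-1)-\eps,\qquad\Vol(g')\leq\Vol(g)+j\int|du|.
\end{equation}

Second, a bound on $\int|du|$ under this curvature hypothesis implies a bound for all metrics.

\begin{lemma}\label{conf}
Suppose that $\int|du|_{\hat g}\,dv_{\hat g}\geq\mathfrak c>0$ for all $\hat g$ conformal to $g$ with $R_{\hat g}\geq-n(n-1)$. Then
$$\mathfrak c\leq(n(n-1))^{-n/2}\|R_g^-\|_{L^n}^{n/2}\|du\|_{L^2}.$$
Equality holds only if $R_g$ is a negative constant and $|du|$ is constant.
\end{lemma}

\begin{proof}
By scaling, no conformal metric has $R\geq0$. So there is a metric $\hat g=\phi^2g$ with $R_{\hat g}=-n(n-1)$. The function $\psi=\phi^{(n-1)/2}$ satisfies $-c_m\Delta\psi+R_g\psi=-n(n-1)\phi^2\psi$. Multiplying by $\psi^3$ gives
$$3c_m\int\psi^2|d\psi|^2+n(n-1)\int\phi^{2n}\leq\int R_g^-\phi^{2n-2}.$$
Hence $n(n-1)\|\phi^2\|_{L^n}\leq\|R_g^-\|_{L^n}$. Also $\mathfrak c\leq\int\phi^n|du|\leq\|\phi^2\|_{L^n}^{n/2}\|du\|_{L^2}$. Equality forces $\phi$, and then $R_g$ and $|du|$, to be constant.
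\end{proof}

\begin{proof}[Proof of Theorem \ref{km}]
Suppose first that $R_g\geq-n(n-1)$. Apply \eqref{spec} to the data in \eqref{stretch}, with $L=j$. Since $K+n(n-1)=mK$, letting $\eps\to0$ gives
$$j\,\M(F_*\alpha)\leq\Vol(g)+j\int|du|.$$
Letting $j\to\infty$ yields $\M(F_*\alpha)\leq\int|du|$, and so $\M(F_*\alpha)\leq\M_g(\alpha)$. Lemma \ref{conf}, applied to the harmonic map, gives \eqref{km.eq}.

In the case of equality, rescale $g$ and the circle so that $R=-n(n-1)$ and $|du|=1$. Then
$$\Y(g,K|du|^2)=\Vol(g)=L\,\M(F_*\alpha).$$
By \eqref{main.eq} in the normalized conformal metric, $g$ therefore minimizes $\Y(\cdot,K|du|^2)$. The maximizer $\psi$ depends smoothly on the metric, by the implicit function theorem. The first variation of $\Y$ in the direction $\dot g$ is
$$\frac1{2K}\int\langle\Ric+Kg-K\,du^2,\ \dot g\rangle.$$
Thus $\Ric=-K(g-du^2)$, and in particular $\Ric(\nabla u,\nabla u)=0$. Since $u$ is harmonic, Bochner's formula gives $\nabla^2u=0$. The fibers are totally geodesic, with Ricci curvature $-(n-1)$.
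\end{proof}

\begin{proof}[Proof of Corollary \ref{char}]
Let $\Sigma$ be the totally geodesic minimizer. Following \cite{KM,St}, choose metrics $g_r$ which contain the product $\Sigma\times[0,r]$ and are independent of $r$ outside it. Then
$$\|R^-_{g_r}\|_{L^n}^n=(n(n-1))^nr\Vol(\Sigma)+O(1).$$
The map which winds once around $\R/\Z$ along the neck shows that $\|\alpha\|_{H,g_r}^2\leq\Vol(\Sigma)/r$. Letting $r\to\infty$, we see that the infimum in the corollary is at most $\Vol(\Sigma)=\M(\alpha)$. The opposite inequality is Theorem \ref{km}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{schoen}]
Apply Theorem \ref{km} to the product $X=\Sigma\times\R/\Z$ and the class $\alpha=[\Sigma]$. This gives
$$|d|\Vol(M)\leq\M_g(\alpha)\leq\Vol(\Sigma).$$
If equality holds, then \eqref{km.eq} is an equality and $R_g\equiv-n(n-1)$. So $\Ric_g=-(n-1)g$, and the volume entropy of $g$ is at most $n-1$. The equality case of the entropy theorem of \cite{BCG} shows that $F$ is homotopic to a Riemannian covering.
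\end{proof}

\begin{proof}[Proof of Theorem \ref{gromov}]
We use the theorem of \cite{OAI1}: for each $l\geq3$ there is $a_l>0$ such that every closed, connected, oriented Riemannian $l$--manifold has $\int(R^-)^{l/2}$ at least $a_l$ times its simplicial volume. Constants in this proof depend only on $n$. By Lemma \ref{conf}, it suffices to show that $\|\alpha\|_1\leq C\int|du|$ when $R_g\geq-n(n-1)$.

Fix a closed, oriented hyperbolic $3$--manifold $\mathcal E$ which fibers over $\R/\Z$ with connected fiber. By Moser's theorem, it is the mapping torus of an area-preserving diffeomorphism. So its fibers carry metrics $\gamma_\theta$ whose area form is independent of $\theta$.

Take $g'$ and $w$ from \eqref{stretch}, and reduce $w$ modulo $\Z$. Its fibers then represent $j\alpha$. Let $\hat X\to X$ be the pullback of $\mathcal E$ by $w$. For any metric $\hat g$ on $X$, the metric $\hat g+\gamma_w$ on $\hat X$ has scalar curvature
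$$R_{\hat g}+R_\gamma-\tfrac14|\dot\gamma|^2|dw|^2\geq R_{\hat g}-C_1(1+|dw|^2).$$
By \eqref{Y.upper} and \eqref{stretch}, we can choose $\hat g$ conformal to $g'$ with
$$R_{\hat g}\geq C_1|dw|^2-mK,\qquad\Vol(\hat g)\leq C\Vol(g')+1.$$
Then \cite{OAI1} gives $\|\hat X\|_1\leq C(\Vol(g')+1)$.

Let $\mathsf a\in H^n_b(X;\R)$ and $\mathsf b\in H^3_b(\mathcal E;\R)$ be bounded classes. The generic fiber of $\hat X\to\mathcal E$ is a fiber of $w$. So the cup product of the pullbacks of $\mathsf a$ and $\mathsf b$ takes the value $\pm j\,\mathsf a(\alpha)\,\mathsf b([\mathcal E])$ on $[\hat X]$. By the duality between bounded cohomology and the Gromov norm \cite{Gr82},
$$j\,\|\alpha\|_1\|\mathcal E\|_1\leq\|\hat X\|_1\leq C\Big(\Vol(g)+1+j\int|du|\Big).$$
Since $\|\mathcal E\|_1>0$, letting $j\to\infty$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

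\bibitem{Bi} Y. Bi, \emph{A note on the cube inequality}, arXiv:2610.28390.

\bibitem{BZ} Y. Bi, J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BW} S. Brendle, Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{CC} J. Cheeger, T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

\bibitem{CJ} L. Chen, K. Jin, \emph{A sharp hyperbolic volume bound for hypersurfaces in $M^3\times\mathbb S^1$}, arXiv:2608.24057.

\bibitem{Fed} H. Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. 24 (1974), 351--407.

\bibitem{Gr82} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.

\bibitem{Gr4} M. Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023, 1--514.

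\bibitem{KSX} D. Kazaras, A. Song, K. Xu, \emph{Scalar curvature and volume entropy of hyperbolic $3$--manifolds}, arXiv:2312.00138.

\bibitem{KM} P. Kronheimer, T. Mrowka, \emph{Scalar curvature and the Thurston norm}, Math. Res. Lett. 4 (1997), 931--937.

\bibitem{LUY} M. Lesourd, R. Unger, S.-T. Yau, \emph{The positive mass theorem with arbitrary ends}, J. Differential Geom. 128 (2024).

\bibitem{LW} P. Li, J. Wang, \emph{Complete manifolds with positive spectrum, II}, J. Differential Geom. 62 (2002), 143--162.

\bibitem{Mag} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge Univ. Press, 2012.

\bibitem{McC} S. McCormick, \emph{Scalar curvature, volume comparison and renormalised volume}, arXiv:2612.12750.

\bibitem{Nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958), 931--954.

\bibitem{OAI1} OpenAI, \emph{An integral scalar curvature bound for real simplicial volume}, preprint, October 2026, github.com/openai/math.

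\bibitem{OAI2} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, September 2026, github.com/openai/math.

\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Sch} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365, Springer, 1989, 120--154.

\bibitem{SY1} R. Schoen, S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979), 159--183.

\bibitem{SY2} R. Schoen, S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981), 231--260.

\bibitem{St} D. Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. 122 (2022), 259--269.

\bibitem{Str} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988), 19--64.

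\bibitem{WZ} G. Wang, Y. Zhang, \emph{Stability of the Riemannian positive mass theorem in all dimensions}, arXiv:2609.01540.

\end{thebibliography}
\end{document}
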